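\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\upshape{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\title[Area-minimality and dynamical rigidity]{Area-minimality and dynamical rigidity for mean curvature flow in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

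\begin{abstract}
We prove that a cone of any dimension and codimension in Euclidean space admits only the static mean curvature flow if and only if it is area-minimizing. The result holds over the integers and modulo $p$, for weak flows in the sense of Ilmanen, and with no regularity assumption on the cone. In higher codimension, rigidity was previously known for calibrated cones and smooth flows. Following the direction energy method of Miura and Rupp, we replace the infinite area by an adapted energy, which in our case requires no calibration.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Barriers} are the reason why an area-minimizing hypercone, however singular, does not move under mean curvature flow. Its complement is foliated by minimal hypersurfaces \cite{HS,Wang}, and no flow can cross them. Minimal hypercones that are not minimizing do move. Building on Ilmanen's variational construction of self-expanders \cite{Ilm95}, Ding \cite{Ding} and Wang \cite{Wang} showed that they generate smooth non-static self-similar flows. For minimal hypercones, dynamical rigidity is thus equivalent to area-minimality. Whether the same is true in \emph{higher codimension}, where such barriers are unavailable, has to our knowledge remained open; see the discussion in \cite[Section 1.3]{MRcal}.

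For pairs of Lagrangian planes, Lagrangian self-expanders were constructed in the non-minimizing range in \cite{JLT}, and rigidity results in the minimizing range appear in \cite{Neves,IJO}. The strongest general result is due to Miura and Rupp \cite{MRcal}: a \emph{calibrated} cone cannot be desingularized by a smooth proper oriented flow. Their calibrations must be smooth outside a small closed set. However, an area-minimizing current of higher codimension need not admit any calibration, cf.\ \cite{White84}. Nor does the calibration method apply modulo $p$, where triple junctions and non-orientable minimizers occur.

Our approach comes from the work of Miura and Rupp on complete curves \cite{MRnew,MRemb}. They replace the infinite length of a curve $\gamma$ by the \emph{direction energy}
\[
 D[\gamma]=\int_\gamma\big(1-\langle\partial_s\gamma,e_1\rangle\big)\,ds .
\]
The subtracted term depends only on boundary values, so $D$ has the same first variation as the length, but it is nonnegative and can be finite. In \cite{MRemb}, the decay of an energy adapted in this way is combined with variational and cut-and-paste comparisons to take the place of the maximum principle.

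A calibration is one way of producing such a boundary term. We use another one, which always exists: the least area spanning the same boundary. For an $m$-cycle $T$ in $\R^n$ with mass measure $\|T\|$, and a Radon measure $\mu\ge\|T\|$, this leads to the \emph{area deficit}
\begin{equation}\label{eq:deficit}
 \D[\mu,T]\coloneqq\sup_{K,Z}\big(\mu(K)-\|T+Z\|(K)\big),
\end{equation}
where $K$ is compact and $Z$ is an $m$-cycle supported in $K$. The deficit vanishes exactly when $\mu=\|T\|$ and $T$ is area-minimizing. For curves of finite direction energy it equals $D$, see Lemma \ref{lem:direction}.

Throughout, $1\le m<n$ and the coefficient group is $\Z$ or $\Z_p$ with $p\ge2$. We work with Ilmanen's \emph{enhanced motions} \cite{Ilm94}, that is, Brakke flows $\mu_t$ carrying a continuous family of cycles $T_t$, see Definition \ref{def:motion}. They include all smooth proper flows, oriented unless the coefficient group is $\Z_2$. A motion \emph{starts from} a cycle $T$ if $(\mu_0,T_0)=(\|T\|,T)$, and it is \emph{static} if $(\mu_t,T_t)$ does not depend on $t$. It is \emph{self-expanding} if, for $t>0$, we have $\mu_t=\|T_t\|$ and $T_t$ is the dilation of $T_1$ by $\sqrt t$.

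\begin{theorem}\label{thm:cone}
For an $m$-dimensional cone $C$ in $\R^n$, the following are equivalent.
\begin{enumerate}
\item $C$ is area-minimizing.
\item Every enhanced motion starting from $C$ is static.
\item Every self-expanding enhanced motion starting from $C$ is static.
\end{enumerate}
\end{theorem}

\begin{remark}
The cycles $T_t$ cannot be dispensed with, because a Brakke flow may vanish suddenly. Their orientation also matters. Consider the complex lines $P_\varepsilon=\{z_2=\varepsilon z_1\}$ in $\mathbf C^2$. The cone $P_0+P_\varepsilon$ is minimizing. For small $\varepsilon>0$ the cone $P_0-P_\varepsilon$ is not, since its link bounds an annulus of area $O(\varepsilon)$. Both cones have the same mass measure, yet only the first is rigid. Hence no argument that sees only supports can prove Theorem \ref{thm:cone}.
\end{remark}

The rigidity is a consequence of the following decay property, which is a calibration-free counterpart of the energy identity in \cite{MRcal}.

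\begin{theorem}\label{thm:decay}
Consider an enhanced motion on $[0,t_*)$ such that $\mu_0(B_R)\le C_0e^{C_0R^2}$ for some $C_0>0$ and all $R>0$. Then, for all $0\le t_1<t_2<t_*$,
\begin{equation}\label{eq:decay}
 \D[\mu_{t_2},T_{t_2}]+\int_{t_1}^{t_2}\!\!\int|H|^2\,d\mu_t\,dt\le\D[\mu_{t_1},T_{t_1}].
\end{equation}
Equality holds whenever Brakke's inequality is an equality, in particular for smooth proper flows.
\end{theorem}

In fact, rigidity requires minimality only at small scales. The next result therefore also covers unstable minimal submanifolds with singularities.

\begin{theorem}\label{thm:local}
Let $T$ be an $m$-cycle that is area-minimizing in every ball of some fixed radius $r>0$. Suppose that $\|T\|(B_R)\le C_0e^{C_0R}$ for some $C_0>0$ and all $R>0$. Then every enhanced motion starting from $T$ is static.
\end{theorem}

The main difficulty is to localize \eqref{eq:deficit}. If $T_t$ is joined to $T_0$ along a large sphere in the usual way, the error is linear in the displacement, whereas the gain is quadratic in $H$. We instead build the competitor from the flow itself, by cutting its space-time track along a hypersurface that descends from time $t$ to time $0$, see Lemma \ref{lem:cut}. The linear part of the resulting error is exactly the flux term in Brakke's inequality, and the two cancel. This gives the local estimate in Theorem \ref{thm:estimate}, from which Theorems \ref{thm:decay} and \ref{thm:local} follow.

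For the converse in Theorem \ref{thm:cone} we follow Ilmanen's idea of minimizing a weighted area \cite{Ilm95}. In Section \ref{sec:expander} we check, without using barriers, that the minimizer attains the given cone both as a cycle and as a measure.

\section{Preliminaries}

\subsection{Chains}
A \emph{chain} is a locally rectifiable current, or a locally rectifiable flat chain modulo $p$, according to the coefficient group. We write $\|T\|$ for its mass measure and $\M(T)$ for its total mass. A \emph{cycle} is a chain without boundary, and a \emph{cone} is a cycle invariant under all dilations $\delta_\lambda(x)=\lambda x$, $\lambda>0$. Convergence of chains is local flat convergence.

We use the following facts from \cite[Chapter 4]{Fed}; see \cite[4.2.26]{Fed} for the versions modulo $p$. Cycles with locally bounded mass form a compact class, and mass is lower semicontinuous on open sets. A compactly supported $k$-cycle $Z$ with $k\ge1$ bounds a chain of mass at most $c\,\M(Z)^{1+1/k}$. If $W$ and $\partial W$ are chains and $f$ is Lipschitz, then for almost every $a$ the \emph{slice}
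\[
 \partial(W\res\{f>a\})-(\partial W)\res\{f>a\}
\]
is a chain. It is carried by the intersection of $\{f=a\}$ with the carrier of $W$, and it has the multiplicity of $W$.

\subsection{Area deficit}
For an open set $U\subset\R^n$, we define $\D_U[\mu,T]$ by \eqref{eq:deficit} with the restriction $K\subset U$. Thus $T$ is area-minimizing in $U$ if and only if $\D_U[\|T\|,T]=0$, and $\D_{B_R}$ increases to $\D$ as $R\to\infty$. Since $\|T+Z\|=\|T\|\le\mu$ outside $K$, we have
\begin{equation}\label{eq:cutoff}
 \mu(K)-\|T+Z\|(K)\le\mu(\zeta)-\|T+Z\|(\zeta)
\end{equation}
whenever $\zeta\in C_c(\R^n)$ is nonnegative and equals $1$ on $K$.

The next lemma relates the deficit to the direction energy. It is not needed for the proofs.

\begin{lemma}\label{lem:direction}
Let $\gamma\colon\R\to\R^n$ be a smooth unit-speed curve with $D[\gamma]<\infty$. Let $\mu$ and $T$ be the induced measure and integral cycle. Then $\D[\mu,T]=D[\gamma]$.
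\end{lemma}

\begin{proof}
The curve is proper, since $\langle\gamma(s),e_1\rangle=s+O(1)$. For $K$ and $Z$ as in \eqref{eq:deficit} we have $Z(dx_1)=0$. Hence $\|T+Z\|(K)\ge(T\res K)(dx_1)$, which gives $\D\le D$. Conversely, replacing $\gamma|_{[-s,s]}$ by its chord $v_s=\gamma(s)-\gamma(-s)$ gives $\D\ge2s-|v_s|$. As $\gamma'-e_1\in L^2$, the component of $v_s$ orthogonal to $e_1$ is $o(\sqrt s)$. Therefore $2s-|v_s|=2s-\langle v_s,e_1\rangle+o(1)\to D[\gamma]$.
\end{proof}

\subsection{Enhanced motions}
An \emph{integral Brakke flow} on $[0,t_*)$ is a family of Radon measures $\mu_t$ on $\R^n$, locally bounded in $t$, with the following properties. For almost every $t$, the measure $\mu_t$ is the weight of an integral $m$-varifold with generalized mean curvature $H$. The function $|H|^2$ is locally integrable on $[0,t_*)\times\R^n$ with respect to $d\bar\mu\coloneqq d\mu_t\,dt$. Finally,
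\begin{equation}\label{eq:Brakke}
 \mu_{t_2}(\phi(t_2))-\mu_{t_1}(\phi(t_1))\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\langle\nabla\phi,H\rangle-\phi|H|^2\big)\,d\bar\mu
\end{equation}
for all $0\le t_1<t_2<t_*$ and all nonnegative $\phi\in C^1_c([t_1,t_2]\times\R^n)$.

We need three standard properties. First, $H$ is almost everywhere orthogonal to the tangent plane of $\mu_t$ \cite[5.8]{Brakke}. Second, by the clearing-out lemma \cite[6.3]{Brakke}, \cite[12.2]{Ilm94}, there are $\beta,c_0>0$ depending only on $m,n$ such that
\begin{equation}\label{eq:clearing}
 \mu_{t-\beta r^2}(B_r(x))\ge c_0r^m\qquad\text{if }(t,x)\in\spt\bar\mu\text{ and }0<\beta r^2<t.
\end{equation}
Third, take $\phi=(4r^2-|x-y|^2-2mt)_+^3$ in \eqref{eq:Brakke}. Integrating the term $\langle\nabla\phi,H\rangle$ by parts gives
\begin{equation}\label{eq:dissipation}
 \int_0^{\tau}\!\!\int_{B_r(y)}|H|^2\,d\bar\mu\le8\,\mu_0(B_{2r}(y))\qquad\text{if }2m\tau\le r^2.
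\end{equation}

\begin{definition}\label{def:motion}
An \emph{enhanced motion} on $[0,t_*)$ consists of an integral Brakke flow $\mu_t$, of $m$-cycles $T_t$ with $\|T_t\|\le\mu_t$, and of an $(m+1)$-chain $W$ in $[0,t_*)\times\R^n$, called the \emph{track}. We require that $\|W\|(\{t\}\times\R^n)=0$ for every $t$, and that
\begin{equation}\label{eq:track}
 \partial\big(W\res\{t_1<t<t_2\}\big)=[t_2]\times T_{t_2}-[t_1]\times T_{t_1}\qquad\text{for }0\le t_1<t_2<t_*.
\end{equation}
\end{definition}

This class contains the motions of \cite[8.1]{Ilm94}. It also contains every smooth proper flow on $(0,t_*)$, oriented unless the coefficient group is $\Z_2$, whose measures and cycles converge as $t\to0$. Indeed, \eqref{eq:dissipation} applied from small positive times shows that the track has locally finite mass up to $t=0$, so \eqref{eq:Brakke} and \eqref{eq:track} extend to $t_1=0$. This covers the flows with an oriented initial trace considered in \cite{MRcal}.

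We abbreviate $\D_U(t)\coloneqq\D_U[\mu_t,T_t]$, and we write $\pi(t,x)\coloneqq x$.

\subsection{Velocity of the track}
Definition \ref{def:motion} does not require the cycles to move with velocity $H$. We now show that they do. Step 3 below is the blow-up argument of Mugnai and R\"oger \cite{MuRo}; see \cite{ST} for a related result in codimension one.

\begin{proposition}\label{prop:velocity}
At $\|W\|$-almost every point, the tangent plane of $W$ is spanned by $(1,H)$ and the tangent plane of $\mu_t$. Moreover,
\begin{equation}\label{eq:massW}
 d\|W\|=\sqrt{1+|H|^2}\;d\|T_t\|\,dt .
\end{equation}
\end{proposition}

\begin{proof}
We may work in $\{t>0\}$.

\emph{Step 1: $\spt W\subset\spt\bar\mu$.}
Suppose that $\bar\mu(I\times B_{2\rho})=0$ for an open interval $I$ and a ball $B_{2\rho}$ with any center. Then $T_t$ vanishes in $B_{2\rho}$ for $t$ in a dense set $I'\subset I$. Fix $a<b$ in $I'$ and $\varepsilon\in(0,1)$. Since $\|W\|$ charges no time slice, we can divide $(a,b)$ by points of $I'$ into finitely many intervals $I_i$ with $\varepsilon_i\coloneqq\|W\|(I_i\times B_{2\rho})\le\varepsilon$.

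By \eqref{eq:track}, the chain $W\res(I_i\times\R^n)$ has no boundary in $\R\times B_{2\rho}$. Slicing gives $\rho_i\in(\rho,2\rho)$ such that $W_i\coloneqq W\res(I_i\times B_{\rho_i})$ satisfies $\M(\partial W_i)\le\varepsilon_i/\rho$. Apply the isoperimetric inequality first to $\partial W_i$, and then to the difference of $W_i$ and the resulting filling. This bounds the flat norm of $W_i$ by $c\,\varepsilon_i^{1+1/(m+1)}$, with $c=c(m,n,\rho)$. Hence $\sum_iW_i\to0$ as $\varepsilon\to0$. These sums agree with $W$ in $(a,b)\times B_\rho$, so $W$ vanishes there.

\emph{Step 2: $\Hd^{m+1}\res\spt\bar\mu\ll\bar\mu$.}
Let $z=(t_0,x_0)\in\spt\bar\mu$, let $r$ be small, and put $s=t_0-\beta r^2$. Choose a cutoff $\zeta$ between $B_r(x_0)$ and $B_{2r}(x_0)$ with $|\nabla\zeta|\le2/r$. By \eqref{eq:clearing} and \eqref{eq:Brakke}, every $t\in(s-r,s)$ satisfies
\[
 c_0r^m\le\mu_s(\zeta)\le\mu_t(B_{2r}(x_0))+\frac2r\int_{s-r}^{s}\int_{B_{2r}(x_0)}|H|\,d\bar\mu .
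\]
Integrating in $t$, we see that $\nu\coloneqq(1+|H|)\bar\mu$ gives mass at least $c_0r^{m+1}/2$ to the space-time ball of radius $3r$ about $z$. The density theorem \cite[Theorem 3.2]{Simon} then yields $\Hd^{m+1}\res\spt\bar\mu\le c\,\nu$.

\emph{Step 3: Tangency.}
By \eqref{eq:Brakke}, the functional
\[
 \phi\mapsto\int\big(\partial_t\phi+\langle\nabla\phi,H\rangle-\phi|H|^2\big)\,d\bar\mu
\]
is a nonnegative distribution. Hence the space-time divergence of $(1,H)\bar\mu$ is a signed Radon measure $\varsigma$.

Let $N\subset\spt\bar\mu$ be the rectifiable carrier of $W$. We differentiate with respect to $\Hd^{m+1}\res N$. At $\Hd^{m+1}$-almost every $z\in N$ we have $|\varsigma|(B_r(z))=O(r^{m+1})$, and the blow-ups of $(1,H)\bar\mu$ at $z$, normalized by $r^{-m-1}$, converge to
\[
 g(z)\,(1,H(z))\,\Hd^{m+1}\res T_zN .
\]
Here $g(z)>0$ by Step 2. The divergence of these blow-ups has mass $O(r)$ on compact sets, so the limit is divergence-free. This forces $(1,H(z))\in T_zN$.

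In particular, the time function has nonzero tangential gradient almost everywhere on $N$. For almost every $t$, the cycle $T_t$ is the slice of $W$ at time $t$. Its tangent plane $T_zN\cap\{dt=0\}$ agrees almost everywhere with that of $\mu_t$, because $\|T_t\|\le\mu_t$. This proves the first assertion. Since $H$ is orthogonal to this plane, the tangential gradient of $t$ has length $(1+|H|^2)^{-1/2}$, and the coarea formula gives \eqref{eq:massW}.
\end{proof}

\begin{corollary}\label{cor:static}
If $\mu_0=\|T_0\|$ and $H=0$ holds $\bar\mu$-almost everywhere on $(0,\tau)\times\R^n$, then the motion is static on $[0,\tau]$.
\end{corollary}

\begin{proof}
Let $s\le\tau$. The Jacobian of $\pi$ vanishes on $W\res\{0<t<s\}$, so the projection of this chain is zero. Thus $T_s=T_0$ by \eqref{eq:track}. By \eqref{eq:Brakke}, we then have $\mu_s\le\mu_0=\|T_s\|\le\mu_s$.
\end{proof}

\section{Minimality preservation}

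Here we prove Theorems \ref{thm:decay} and \ref{thm:local}. We fix an enhanced motion and times $0\le t_1<t_2<t_*$. For a test function $\phi$, put
\[
 J_\phi\coloneqq\big(|\partial_t\phi|^2+2\,\partial_t\phi\,\langle\nabla\phi,H\rangle+|\nabla\phi|^2|H|^2\big)^{1/2}.
\]
The key step is a cut-and-paste comparison in space-time.

\begin{lemma}\label{lem:cut}
Let $U\subset\R^n$ be open and let $\phi\in C^1_c([t_1,t_2]\times U)$ satisfy $0\le\phi\le1$. Let $\{s,s'\}=\{t_1,t_2\}$, and let $Z$ be an $m$-cycle supported in $\{\phi(s')=1\}$. Then
\begin{equation}\label{eq:cut}
 \mu_s(\phi(s))-\|T_{s'}+Z\|(\phi(s'))\le\D_U(s)+\int_{t_1}^{t_2}\!\!\int J_\phi\,d\bar\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $W'=\pm W\res\{t_1<t<t_2\}$, with the sign chosen so that $\partial W'=[s']\times T_{s'}-[s]\times T_s$. For almost every $a\in(0,1)$, let $X_a$ be the slice of $W'$ by $\phi$ at level $a$. Then
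\[
 Y_a\coloneqq\pi_\#\partial(W'\res\{\phi>a\})=T_{s'}\res\{\phi(s')>a\}-T_s\res\{\phi(s)>a\}+\pi_\#X_a
\]
is a cycle supported in the compact set $K\coloneqq\pi(\spt\phi)\subset U$. Moreover,
\[
 T_s+Y_a+Z=T_s\res\{\phi(s)\le a\}+(T_{s'}+Z)\res\{\phi(s')>a\}+\pi_\#X_a .
\]
Using $Y_a+Z$ in the definition of $\D_U(s)$, together with $\|T_s\|\le\mu_s$, we obtain
\[
 \D_U(s)\ge\mu_s(\{\phi(s)>a\})-\|T_{s'}+Z\|(\{\phi(s')>a\})-\M(\pi_\#X_a).
\]
We integrate this over $a\in(0,1)$. It remains to estimate the last term.

Let $\xi$ be a unit tangent $(m+1)$-vector of $W'$. The contraction $\xi\res d\phi$ spans the tangent plane of the slice, and its norm is the length of the tangential gradient of $\phi$. The area and coarea formulas therefore give
\begin{equation}\label{eq:coarea}
 \int_0^1\M(\pi_\#X_a)\,da\le\int\big|\pi_\#(\xi\res d\phi)\big|\,d\|W'\| .
\end{equation}
Choose an orthonormal basis $v_1,\dots,v_m$ of the tangent plane of $\mu_t$ such that $v_2,\dots,v_m$ are orthogonal to $\nabla\phi$. By Proposition \ref{prop:velocity},
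\[
 \sqrt{1+|H|^2}\;\xi=\pm(1,H)\wedge v_1\wedge\dots\wedge v_m .
\]
Consequently,
\[
 \sqrt{1+|H|^2}\;\pi_\#(\xi\res d\phi)=\pm\Big(\big(\partial_t\phi+\langle\nabla\phi,H\rangle\big)v_1-\langle\nabla\phi,v_1\rangle H\Big)\wedge v_2\wedge\dots\wedge v_m .
\]
As $H$ is orthogonal to every $v_i$, the squared norm of the right-hand side is
\[
 \big(\partial_t\phi+\langle\nabla\phi,H\rangle\big)^2+\langle\nabla\phi,v_1\rangle^2|H|^2\le J_\phi^2 .
\]
By \eqref{eq:massW} and $\|T_t\|\le\mu_t$, the right-hand side of \eqref{eq:coarea} is thus at most $\int_{t_1}^{t_2}\!\int J_\phi\,d\bar\mu$.
\end{proof}

We apply this to functions $\phi$ that are monotone in time and satisfy $|\nabla\phi|^2=2\psi|\partial_t\phi|$ for some bounded $\psi\ge0$. Where $\partial_t\phi\ne0$, we use $\sqrt{u}\le\alpha+(u-\alpha^2)/(2\alpha)$ with $u=J_\phi^2$ and $\alpha=|\partial_t\phi|$. This gives
\begin{equation}\label{eq:J}
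 J_\phi\le\pm\big(\partial_t\phi+\langle\nabla\phi,H\rangle\big)+\psi|H|^2\qquad\text{if }\pm\partial_t\phi\ge0 .
\end{equation}
Where $\partial_t\phi=0$ we also have $\nabla\phi=0$, and \eqref{eq:J} is trivial.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,\frac12]$, $\chi=0$ on $[\frac34,\infty)$, and $|\chi'|\le8$. The exponential weight in the next proof is of the kind familiar from Gaussian bounds for the heat equation \cite{Aronson}.

\begin{theorem}\label{thm:estimate}
Let $y\in\R^n$, $r>0$, and $\sigma\coloneqq r^2/(32(t_2-t_1))$. Then
\begin{equation}\label{eq:estimate}
\begin{split}
 \D_{B_{r/8}(y)}(t_2)&+\int_{t_1}^{t_2}\!\!\int_{B_{r/8}(y)}|H|^2\,d\bar\mu\\
 &\le\D_{B_r(y)}(t_1)+\frac{e^{-\sigma}}{\sigma}\int_{t_1}^{t_2}\!\!\int_{B_r(y)}|H|^2\,d\bar\mu .
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Take $y=0$. Let $h\colon\R\to[0,1]$ be smooth, with $h=0$ on $(-\infty,\frac14]$ and $h=1$ on $[\frac38,\infty)$. Define
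\[
 \Phi(u)\coloneqq\chi(u)\exp\Big(-8\sigma\int_0^uh\Big),\qquad
 \phi(t,x)\coloneqq\Phi\Big(\frac{|x|}r+\frac{t-t_1}{8(t_2-t_1)}\Big).
\]
Then $\phi\in C^1_c([t_1,t_2]\times B_r)$, $0\le\phi\le1$, $\partial_t\phi\le0$, and $\phi=1$ on $[t_1,t_2]\times B_{r/8}$. We have $|\nabla\phi|^2=2\psi|\partial_t\phi|$ with $\psi=|\Phi'|/(8\sigma)$, evaluated at the same argument as $\Phi$. On the support of $\chi'$ the exponential factor is at most $e^{-\sigma}$, so $|\Phi'|\le8\sigma\Phi+8e^{-\sigma}$. Since $\psi$ vanishes in $B_{r/8}$ and outside $B_r$, it follows that
\begin{equation}\label{eq:weight}
 \phi-\psi\ge\mathbf 1_{B_{r/8}}-\sigma^{-1}e^{-\sigma}\mathbf 1_{B_r}.
\end{equation}

Let $K\subset B_{r/8}$ be compact and let $Z$ be a cycle supported in $K$. Add \eqref{eq:cut}, with $s=t_1$ and $U=B_r$, to Brakke's inequality \eqref{eq:Brakke}. By \eqref{eq:J}, the terms $\partial_t\phi+\langle\nabla\phi,H\rangle$ cancel, and we obtain
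\[
 \mu_{t_2}(\phi(t_2))-\|T_{t_2}+Z\|(\phi(t_2))+\int_{t_1}^{t_2}\!\!\int(\phi-\psi)|H|^2\,d\bar\mu\le\D_{B_r}(t_1).
\]
Now use \eqref{eq:cutoff} and \eqref{eq:weight}, and take the supremum over $K$ and $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
By \eqref{eq:dissipation}, for $y=0$ and large $r$, the last integral in \eqref{eq:estimate} is at most $8C_0e^{4C_0r^2}$. If $t_2-t_1<1/(128C_0)$, the last term therefore tends to zero as $r\to\infty$, and \eqref{eq:decay} follows. The general case follows by subdividing $[t_1,t_2]$.

Now suppose that \eqref{eq:Brakke} is an equality. Let $Z$ be a cycle supported in a compact set $K\subset B_R$, and let $\kappa>0$. The function
\[
 \phi(t,x)\coloneqq\chi\big(|x|-R-\kappa(t-t_1)\big)
\]
has $\partial_t\phi\ge0$ and $\psi\le4/\kappa$, and it equals $1$ on $K$. We apply \eqref{eq:cut} with $s=t_2$, then \eqref{eq:J}, and then the equality in \eqref{eq:Brakke}. This yields
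\[
 \mu_{t_1}(\phi(t_1))-\|T_{t_1}+Z\|(\phi(t_1))\le\D(t_2)+\Big(1+\frac4\kappa\Big)\int_{t_1}^{t_2}\!\!\int|H|^2\,d\bar\mu .
\]
Using \eqref{eq:cutoff}, taking the supremum, and letting $\kappa\to\infty$, we obtain the reverse of \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $0<\tau<t_*$ satisfy $2m\tau\le r^2$. Put $\sigma=r^2/(32\tau)$ and
\[
 q(\rho)\coloneqq\sup_{|y|\le\rho}\int_0^\tau\!\!\int_{B_{r/8}(y)}|H|^2\,d\bar\mu .
\]
By \eqref{eq:dissipation}, we have $q(\rho)\le8C_0e^{C_0(\rho+2r)}$. Each ball $B_r(y)$ is covered by $N=N(n)$ balls of radius $r/8$ with centers in $B_r(y)$. Since $\D_{B_r(y)}(0)=0$, Theorem \ref{thm:estimate} gives
\[
 q(\rho)\le N\sigma^{-1}e^{-\sigma}\,q(\rho+r).
\]
If $\tau$ is so small that $N\sigma^{-1}e^{-\sigma}e^{C_0r}<1$, iterating this inequality shows that $q\equiv0$. By Corollary \ref{cor:static}, the motion is static on $[0,\tau]$. The smallness required of $\tau$ depends only on $m,n,r,C_0$, so we may restart at time $\tau$ and repeat the argument.
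\end{proof}

\begin{remark}
Theorem \ref{thm:estimate} also applies to compact flows. Suppose that a motion starts from a cycle $T$ that is area-minimizing in just one ball $B_r(y)$. Then \eqref{eq:estimate} and \eqref{eq:dissipation} give, for $2m\tau\le r^2$,
\[
 \int_0^\tau\!\!\int_{B_{r/8}(y)}|H|^2\,d\bar\mu\le\frac{256\,\tau}{r^2}\,e^{-r^2/(32\tau)}\,\|T\|(B_{2r}(y)).
\]
\end{remark}

\section{Self-expanders from non-minimizing cones}\label{sec:expander}

We now complete the proof of Theorem \ref{thm:cone}. Let $C$ be a cone, and define $\Theta$ by $\|C\|(B_r)=\Theta r^m/m$. Put
\[
 w(r)\coloneqq e^{r^2/4},\qquad V(r)\coloneqq\int_0^rw(\rho)\rho^{m-1}\,d\rho,\qquad F_S(r)\coloneqq\int_{\bar B_r}w(|x|)\,d\|S\| ,
\]
so that $F_C=\Theta V$. A chain is \emph{$w$-minimizing} if it minimizes the weighted mass $\int w(|x|)\,d\|S\|$, which is the mass in a smooth conformal metric. We write $x^\perp$ for the normal part of the position vector. It vanishes almost everywhere on $C$.

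\begin{lemma}\label{lem:monotone}
Let $S$ be an $m$-chain that has no boundary in $B_R$ and is $w$-minimizing there. Suppose that $F_S(R)\le\Theta V(R)$. Then, for $0<r\le R$,
\begin{equation}\label{eq:bounds}
 F_S(r)\le\Theta V(r),\qquad\|S\|(\bar B_r)\le\frac{\Theta r^m}m,\qquad\int_{\bar B_R}\frac{|x^\perp|^2}{|x|^m}\,d\|S\|\le8\Theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell(r)$ be the mass of the slice of $S$ by $|x|$ at level $r$. For almost every $r<R$, comparison with the cone over this slice gives
\[
 F_S(r)\le\frac{V(r)\ell(r)}{r^{m-1}}=\frac{V(r)}{V'(r)}\,w(r)\ell(r).
\]
Under the map $x\mapsto|x|$, the measure $dF_S$ is the image of $w\|S\|$. By the coarea formula, $\ell(r)\,dr$ is the image of $(1-|x^\perp|^2/|x|^2)^{1/2}\|S\|$. Since $1-\sqrt{1-u}\ge u/2$, the product rule for $F_S/V$ yields, for $0<r<R$,
\begin{equation}\label{eq:monotone}
 \frac{F_S(r)}{V(r)}+\int_{\bar B_R\setminus\bar B_r}\frac{w(|x|)}{V(|x|)}\,\frac{|x^\perp|^2}{2|x|^2}\,d\|S\|\le\frac{F_S(R)}{V(R)}\le\Theta .
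\end{equation}
This proves the first bound. The second follows by comparing with $C$ in the identity
\[
 \|S\|(\bar B_r)=\frac{F_S(r)}{w(r)}+\int_0^rF_S(\rho)\,\frac{w'(\rho)}{w(\rho)^2}\,d\rho .
\]
For the third, let $r\to0$ in \eqref{eq:monotone} and use
\[
 V(r)\le r^{m-1}\int_0^re^{r\rho/4}\,d\rho\le4r^{m-2}w(r).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:expander}
Every cone $C$ is the initial datum of a self-expanding enhanced motion on $[0,\infty)$ for which $T_1$ is $w$-minimizing.
\end{theorem}

\begin{proof}
\emph{Step 1: The profile.}
For $R>0$, minimize the weighted mass among chains in $\bar B_R$ with boundary $\partial(C\res B_R)$. Lemma \ref{lem:monotone} applies to the minimizer, since $C\res B_R$ is a competitor. Adding $C\res(\R^n\setminus B_R)$ to the minimizer gives a cycle $S_R$ with
\begin{equation}\label{eq:global}
 \|S_R\|(B_r)\le\frac{\Theta r^m}m\quad\text{for all }r>0,\qquad\int\frac{|x^\perp|^2}{|x|^m}\,d\|S_R\|\le8\Theta .
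\end{equation}
Along a sequence $R\to\infty$, these cycles converge to a cycle $S$. By the compactness theorem for minimizers (\cite[Theorem 34.5]{Simon}, and \cite{DHMS} modulo $p$), the limit $S$ is $w$-minimizing in $\R^n$. Lower semicontinuity gives $F_S\le\Theta V$. Hence, by Lemma \ref{lem:monotone}, the cycle $S$ also satisfies \eqref{eq:global}.

\emph{Step 2: The initial datum.}
Let $S'$ be either $S$ or one of the $S_R$, and put $S'(t)\coloneqq(\delta_{\sqrt t})_\#S'$. Let $W'$ be the image of $(0,\infty)\times S'$ under $(t,x)\mapsto(t,\sqrt t\,x)$. Its tangent planes are spanned by those of $S'(t)$ and by $(1,x^\perp/(2t))$. By scaling, \eqref{eq:global} gives
\[
 \|S'(t)\|(B_\rho)\le\frac{\Theta\rho^m}m,\qquad\int_{B_\rho}|x^\perp|^2\,d\|S'(t)\|\le8\Theta\rho^mt .
\]
The Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:swept}
 \int_0^\tau\!\!\int_{B_\rho}\frac{|x^\perp|}{2t}\,d\|S'(t)\|\,dt\le3\Theta\rho^m\sqrt\tau .
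\end{equation}
The left-hand side bounds the mass in $B_\rho$ of $\pi_\#(W'\res\{s<t<\tau\})$, whose boundary is $S'(\tau)-S'(s)$.

For fixed $R$ we have $S_R(s)\to C$ as $s\to0$, because the two cycles differ only in $\bar B_{\sqrt sR}$, where their masses tend to zero. So the flat distance in $B_\rho$ between $S_R(\tau)$ and $C$ is at most $3\Theta\rho^m\sqrt\tau$. This bound is independent of $R$, and thus holds for $T_\tau\coloneqq S(\tau)$ as well. Hence $T_\tau\to C$ as $\tau\to0$.

Put $\mu_t\coloneqq\|T_t\|$. Any limit of $\mu_t$ as $t\to0$ dominates $\|C\|$ by lower semicontinuity. It also gives each ball $B_\rho$ mass at most $\Theta\rho^m/m=\|C\|(B_\rho)$. Therefore $\mu_t\to\|C\|$, and we set $(\mu_0,T_0)\coloneqq(\|C\|,C)$.

\emph{Step 3: The motion.}
Since $S$ is stationary for the weighted mass, its mean curvature is $x^\perp/2$. Thus $\mu_t$ has mean curvature $H=X^\perp$, where $X\coloneqq x/(2t)$. As $T_t$ is transported by $X$, for $t>0$ we have
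\begin{align*}
 \frac d{dt}\mu_t(\phi(t))&=\int\big(\partial_t\phi+\langle\nabla\phi,X^\perp\rangle+\Div_{T_t}(\phi X)\big)\,d\mu_t\\
 &=\int\big(\partial_t\phi+\langle\nabla\phi,H\rangle-\phi|H|^2\big)\,d\mu_t .
\end{align*}
Moreover, by \eqref{eq:global},
\[
 \int_0^\infty\!\!\int_{B_\rho}|H|^2\,d\bar\mu=\frac14\int|x^\perp|^2\int_0^{\rho^2/|x|^2}t^{m/2-1}\,dt\,d\|S\|\le\frac{4\Theta\rho^m}m .
\]
Together with $\mu_t\to\mu_0$, this shows that \eqref{eq:Brakke} holds down to $t_1=0$.

Finally, let $W$ be the chain $W'$ associated with $S$. It charges no time slice, and by \eqref{eq:swept} it has locally finite mass up to $t=0$. The identity \eqref{eq:track} holds for $t_1>0$ by construction, and for $t_1=0$ because $T_t\to C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
A cone has polynomial mass growth. If it is area-minimizing, Theorem \ref{thm:decay} gives $H=0$ for every motion starting from it, and Corollary \ref{cor:static} yields (ii). Clearly (ii) implies (iii).

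Assume (iii). Then the motion in Theorem \ref{thm:expander} is static, so $C=T_1$ is $w$-minimizing. Let $Z$ be a cycle supported in $B_R$. Comparing $C$ with $C+(\delta_\varepsilon)_\#Z$ and rescaling, we find
\[
 \int_{B_R}e^{\varepsilon^2|x|^2/4}\,d\|C\|\le\int_{B_R}e^{\varepsilon^2|x|^2/4}\,d\|C+Z\| .
\]
Letting $\varepsilon\to0$ proves (i).
\end{proof}

In particular, the calibration hypothesis can be removed from the non-desingularization theorem of \cite{MRcal}.

\begin{corollary}
Let $C$ be an area-minimizing cone. Suppose that a smooth proper mean curvature flow, oriented unless the coefficient group is $\Z_2$, converges to $C$ as $t\to0$, both as a measure and as a cycle. Then $\spt C$ is a finite union of planes.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:cone}, we have $\|C\|=\mu_t$, which is the measure of a smooth proper immersion. Its blow-up at the origin is therefore a finite sum of planes. Since $C$ is a cone, this blow-up is $\|C\|$ itself.
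\end{proof}

\begin{remark}
The self-expanders of Theorem \ref{thm:expander} need not be smooth. Their construction also relies on the scale invariance of $C$. We do not know whether a stationary cycle that is not a cone, but has a non-minimizing tangent cone, always admits a non-static motion.
\end{remark}

\end{document}
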